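# THE ALTERNATING GROUP $A_5$ AND THE JORDAN CONSTANT OF THE SPACE CREMONA GROUP

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Jordan constant of the Cremona group of rank three equals $60^3\cdot 3! = 1296000$. More precisely, a finite group acting faithfully on a rationally connected threefold $X$ has a normal abelian subgroup of index less than $60^3$, unless it is one of four extensions $G$ of $A_5^3$. In each of these four cases $G$ determines the pair $(X,G)$ birationally.

## Introduction

All varieties are complex and projective. The finite groups acting symplectically on $K3$ surfaces were found by Nikulin [Ni] and Mukai [Mu]. Kondo [Ko] showed that the largest finite group acting on a $K3$ surface has order 3840, and that it determines the surface. Zhang [Z] studied how far $A_5$ and the other perfect groups can be extended on a $K3$ surface, and when the extension determines the pair. Brandhorst and Hofmann [BH] have since classified all finite group actions on $K3$ surfaces.

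We consider the same two questions, the maximum and the uniqueness at the maximum, for rationally connected threefolds. Here finite abelian groups can be arbitrarily large. So the size of a finite group $G$ is measured by
$$j(G)=\min\{[G:A] \mid A \text{ is a normal abelian subgroup of } G\}.$$
The **Jordan constant** $J(\Gamma)$ of a group $\Gamma$ is the supremum of $j(G)$ over its finite subgroups $G$.

Put $\mathrm{Cr}_n=\mathrm{Bir}(\mathbf P^n)$. Serre [Se] proved that $J(\mathrm{Cr}_2)$ is finite and asked about higher ranks. Finiteness for all $n$ is due to Prokhorov and Shramov [PS1], together with Birkar [Bi]. The exact values are $J(\mathrm{Cr}_1)=60$ and, by Yasinsky [Ya], $J(\mathrm{Cr}_2)=7200$.

In dimension three, the simple groups were classified by Prokhorov [Pr1] and the abelian ones by Loginov [Lo]. The work closest to ours is [PS2]. There Prokhorov and Shramov prove that there is always an abelian subgroup, not necessarily normal, of index at most 10368, and deduce that $J(\mathrm{Cr}_3)\le 10368^2=107495424$. Our first result gives the exact value.

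**Theorem A.** *Let $X$ be a rationally connected threefold and $G\subset \mathrm{Bir}(X)$ a finite group. Then $j(G)\le 1296000$. Moreover $J(\mathrm{Cr}_3)=1296000$.*

All the large values of $j$ come from a single perfect group.

**Theorem B.** *In the situation of Theorem A, we have $j(G)\ge 216000$ if and only if $G$ contains $A_5^3$. In that case $j(G)=|G|$, and $G$ is one of*
$$A_5^3,\qquad A_5^3:C_2,\qquad A_5^3:C_3,\qquad A_5^3:S_3,$$
*where the complement permutes the factors. All four groups occur (Example 1.6).*

**Theorem C.** *If the conditions of Theorem B hold, then $(X,G)$ is birational to one of the four pairs of Example 1.6. In particular $X$ is rational, and each of the four groups forms a single conjugacy class of subgroups of $\mathrm{Cr}_3$.*

**Remark D.** (1) Thus $J(\mathrm{Cr}_n)=60^n\,n!$ for $n\le 3$. The action of $A_5^n:S_n$ on $(\mathbf P^1)^n$ gives this lower bound for every $n$. We have not been able to decide whether equality holds for $n\ge 4$, since our proof uses the classification of Fano threefolds. Nor do we determine the largest value of $j(G)$ below 216000.

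(2) No statement of [Z] is used below. The list in [Z, Theorem A] is incomplete: if $f$ is Klein's icosahedral form of degree 12, then $A_5\times\mu_6$ acts on the elliptic $K3$ surface $y^2=x^3+f(s,t)$.

As in [PS2], we run the equivariant minimal model program and treat singular Fano threefolds through their singular points. The difficulty is normality. Passing from an abelian subgroup to a normal one may square the index, and this loss is too large.

We therefore use the whole measure of Chermak and Delgado [CD], which allows any pair of commuting subgroups. For the stabilizer of a terminal singular point this measure is small, except at certain nodes. The second fundamental form excludes those nodes (Proposition 2.3).

**Notation.**

1. $C_n$ is the cyclic group of order $n$, $V_4=C_2^2$, and $A:B$ is a semi-direct product with $A$ normal.
2. A finite subgroup of $PGL_2$ is **polyhedral** if it is $A_4$, $S_4$ or $A_5$. A polyhedral group has a cyclic subgroup of index $\le 12$. Every other finite subgroup of $PGL_2$ has one of index $\le 2$.
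3. A finite group $G$ is **small** if $j(G)<216000$.

## §1. Preparations and Examples

**(1.0).** For a finite group $G$ we put
$$\delta(G)=\min\{[G:B]\,[G:C] \mid B, C\le G,\ [B,C]=1\}.$$

**Lemma 1.1.**

1. *$G$ has a characteristic abelian subgroup of index $\le\delta(G)$. In particular $j(G)\le\delta(G)$.*
2. *$\delta(G)\le [G:Z(G)]$, and $\delta(G)\le [G:A]^2$ for every abelian subgroup $A$.*
3. *$\delta$ does not increase on passing to a subgroup or a quotient, and $\delta(G_1\times G_2)\le\delta(G_1)\delta(G_2)$.*
4. *$\delta(G)\le [G:H]^2\delta(H)$ for every subgroup $H$.*
5. *Let $C\le G$ be central. If $G/C$ is cyclic, then $G$ is abelian. If $C$ has exponent $\le 2$ and $G/C$ is abelian with two generators, then $G$ has an abelian subgroup of index $\le2$.*

*Proof.* By [CD] (see also [Is, §1G]), the maximum of $|B|\,|C_G(B)|$ is attained by a characteristic abelian subgroup $B$. This gives (1). For (2), (3) and (4), use the pairs $(Z(G),G)$ and $(A,A)$, and take intersections, images and products of commuting pairs.

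The first part of (5) is clear. For the second, let $a,b$ lift the two generators. Then $[a,b^2]=[a,b]^2=1$, so $\langle C,a,b^2\rangle$ is abelian. ∎

**Lemma 1.2.** *Let $G$ be a finite subgroup of $GL_n(\mathbf C)$ or $PGL_n(\mathbf C)$.*

1. *For $n=2,3,4,5$ we have $\delta(G)\le 60,\ 360,\ 25920,\ 25920$, respectively.*
2. *Let $n=3$. Then $\delta(G)\le 216$, unless the image of $G$ in $PGL_3$ is the Valentiner group $A_6$. If $G$ is reducible, then $\delta(G)\le 60$. If $G$ is not primitive, then it has a diagonalizable subgroup of index $\le 12$.*

*Proof.* By (1.1)(3) we may assume that $G\subset GL_n$.

If $G$ is primitive, its image in $PGL_n$ has order at most $60$, $360$, $25920$, $25920$, respectively [Bl], [Br]. For $n=3$ the possible orders are $36, 60, 72, 168, 216, 360$. Now apply (1.1)(2).

A monomial group has $\delta\le (n!)^2$. The only other irreducible imprimitive case is $n=4$ with two blocks of dimension 2, where $\delta\le 2^2\cdot 60^2$. Reducible groups are covered by (1.1)(3) and induction on $n$.

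Finally, for a subgroup of $GL_2\times GL_1$, the inverse image of a cyclic subgroup of $PGL_2$ is diagonalizable. ∎

We shall also use the classical fact that the Valentiner group preserves no plane curve of degree less than 6.

In the next two lemmas, $G$ acts faithfully on $X$, and $X\to Z$ is an equivariant fibration. We write $K=\mathbf C(Z)$ and $X_K$ for the generic fibre. We let $F$ be the kernel of the action on $Z$, and put $B=G/F$.

**Lemma 1.3.** *Suppose that $G=F\times B$. Suppose also that $X_{\overline K}$ is $F$-isomorphic to $Y_{\overline K}$, where $Y$ is a complex $F$-variety and $F$ has trivial centralizer in $\mathrm{Aut}(Y_{\overline K})$. Then $X$ is $G$-birational to $Y\times Z$ with the product action.*

*Proof.* The $F$-isomorphism is unique. Hence it is defined over $K$, and it commutes with the semilinear actions of $B$ on the two sides. ∎

**Lemma 1.4.** *Suppose that $X_K$ is a smooth conic.*

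1. *If $F$ is $A_4$ or $S_4$, then $G$ embeds in $S_4\times B$. If $F=A_5$, then $G=A_5\times B$.*
2. *If $F$ is not polyhedral, then $j(G)\le 2|B|$.*
3. *Suppose that $F$ is not polyhedral. Let $A\le B$ be abelian, with inverse image $\widetilde A$ in $G$. If $A$ is cyclic, then $\widetilde A$ has an abelian subgroup of index $\le 3$. If $\dim Z=2$ and $A$ fixes a point on a smooth model of $Z$, then $\widetilde A$ has one of index $\le 6$.*

*Proof.* A non-trivial element of $F$ has two fixed points on $X_{\overline K}$, with multipliers $\zeta^{\pm1}\in\mathbf C$. Conjugation by $G$ preserves this pair of numbers.

(1) The map $G\to\mathrm{Aut}(F)\times B$ is injective, because $F$ has trivial centre. If $F=A_5$, the multipliers distinguish its two classes of elements of order 5. So $G$ induces only inner automorphisms of $F$.

(2) Let $C=F$ if $F$ is cyclic or $V_4$. Otherwise let $C$ be the cyclic subgroup of index 2 in $F$. Then $C$ is abelian and normal in $G$.

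(3) Let $E$ be the centralizer of $C$ in $\widetilde A$. Then $E\cap F=C$, so $E$ is a central extension of a subgroup of $A$ by $C$. If $C$ is cyclic, then $G$ acts on it by $\pm1$. If $C=V_4$, then $\widetilde A/E$ is an abelian subgroup of $S_3$. In both cases $[\widetilde A:E]\le 3$. For cyclic $A$, the group $E$ is abelian by (1.1)(5).

Now let $A$ fix a point of a smooth surface. Then $A$ acts diagonally on suitable local parameters $x,y$, so its subgroups have two generators. If $C$ has exponent $\le2$, we apply (1.1)(5).

Otherwise $C$ is cyclic of order $\ge3$. Its two fixed points have different multipliers, so each is defined over $K$ and is fixed by $E$. Let $e$ be a basis of the cotangent line at one of them, and write $g(e)=u_ge$ with $u_g\in K^*$ for $g\in E$.

The lexicographic valuation $v:K^*\to\mathbf Z^2$ defined by $x,y$ is $A$-invariant and has residue field $\mathbf C$. So $g\mapsto v(u_g)$ is a homomorphism, and it vanishes because $E$ is finite. The residue of $u_g$ is then a character of $E$ which is faithful on $C$. Thus $E$ embeds in $A\times\mathbf C^*$ and is abelian. ∎

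**Proposition 1.5.** *Let a finite group $B$ act faithfully on a rational surface $S$. Then one of the following holds.*

(a) *$|B|\le 1440$.*

(b) *$B$ is $A_5^2$ or $A_5^2:C_2$, and $S$ is $B$-birational to $\mathbf P^1\times\mathbf P^1$ with the natural action.*

(c) *$B$ has an abelian subgroup $A'$ of index $\le36$, and a subgroup of index $\le 2$ in $A'$ fixes a point on a smooth model of $S$.*

*In particular $\delta(B)\le1440$ in cases (a) and (c), and $\delta(B)\le 7200$ in all cases.*

*Proof.* We may assume that $S$ is smooth, and is either a del Pezzo surface of invariant Picard number 1 or an equivariant conic bundle [DI].

For a del Pezzo surface of degree $\le5$ we have $|B|\le 648$ [DI]. In degree 6, the intersection of $B$ with the torus has index $\le12$ and fixes a point. For $\mathbf P^2$, either $|B|\le360$ or (1.2)(2) gives (c).

For $\mathbf P^1\times\mathbf P^1$, a subgroup of index 2 in $B$ is a subdirect product of two isomorphic subgroups $F_1,F_2$ of $PGL_2$. If they are not polyhedral, (c) holds with index $\le8$. If they are $A_4$ or $S_4$, then $|B|\le1152$. If they are $A_5$, then $|B|=120$ or (b) holds.

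Now let $S\to\mathbf P^1$ be a conic bundle, with kernel $F$ and $D=B/F$. If $F$ and $D$ are both polyhedral, then either $|B|\le 1440$ or $F\cong D\cong A_5$. In the latter case (1.4)(1) and (1.3) give (b).

Otherwise, let $B'$ be the inverse image of a cyclic subgroup of $D$ of least index.

- If $F$ is not polyhedral, (1.4)(3) gives an abelian $A'\le B'$ with $[B:A']\le12\cdot3$.
- If $F$ is polyhedral, then $D$ is not, and (1.4)(1) gives an abelian $A'\le B'$ with $[B:A']\le 2\cdot12$.

The group $A'$ preserves a fibre. If this fibre is singular, $A'$ fixes its node. If it is smooth, $A'$ acts on it through a cyclic group or $V_4$. So (c) holds. ∎

**Example 1.6.** The icosahedral group $A_5$ is its own normalizer in $PGL_2$. So the normalizer of $A_5^3$ in $\mathrm{Aut}((\mathbf P^1)^3)=PGL_2^3:S_3$ is $A_5^3:S_3$, and its centralizer is trivial.

Up to conjugacy there are four groups $G$ between $A_5^3$ and $A_5^3:S_3$. Their orders are $216000$, $432000$, $648000$ and $1296000$. A normal abelian subgroup of such a $G$ meets $A_5^3$ trivially, hence centralizes it, and so is trivial. Thus $j(G)=|G|$.

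We call a pair **standard** if it is birational to one of these four pairs $((\mathbf P^1)^3,G)$.

## §2. The stabilizers of singular points

In this section $P$ is a terminal singular point of a threefold $X$, with maximal ideal $\mathfrak m$. A finite group $H$ acts faithfully on $X$ and fixes $P$. We use the classification of terminal singularities [Mo], [Re].

**Lemma 2.1.** *If $P$ is not Gorenstein, then $\delta(H)\le360$.*

*Proof.* Let $r$ be the index of $P$. The lifts of $H$ to the index-one cover form an extension $H^\sharp$ of $H$ by $\mu_r$. The character of $H^\sharp$ on the fibre of the canonical bundle is faithful on $\mu_r$, so $\mu_r$ is central.

The group $H^\sharp$ acts faithfully on the Zariski tangent space of the cover, which has dimension 3 or 4. In dimension 4, the weights of $\mu_r$ are $(a,-a,1,0)$ with $a$ prime to $r$, or $(1,1,3,2)$ with $r=4$. In every case $H^\sharp\subset GL_3\times GL_1$. Now apply (1.2) and (1.1)(3). ∎

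**Lemma 2.2.** *If $P$ is Gorenstein, then $\delta(H)\le 7200$. Moreover $\delta(H)\le240$, unless $P$ is a node and $H$ acts irreducibly on the 9-dimensional space $\mathfrak m^2/\mathfrak m^3$.*

*Proof.* The germ embeds equivariantly in its tangent space $T=\mathbf C^4$, on which $H$ acts faithfully. It is given by a semi-invariant equation $q+c+\cdots=0$, with $q$ quadratic and $c$ cubic. Since $P$ is a compound Du Val point, $q\neq0$. If $q$ has rank 1, then moreover $c$ does not vanish on the kernel of $q$.

Suppose that $q$ has rank 1 or 3. Then $H\subset GL_3\times GL_1$, and the first factor preserves a plane cubic or a conic. So its projective image is not the Valentiner group, and $\delta(H)\le216$.

Suppose that $q$ has rank 2. Then $H\subset GL_2\times GL_2$, and one factor preserves a pair of lines. So $\delta(H)\le 4\cdot 60$.

Suppose that $q$ has rank 4, so that $P$ is a node. Write $T=U_1\otimes U_2$ with $\dim U_i=2$. Let $H_0\le H$ be the subgroup preserving each ruling of $\{q=0\}$. Let $F_i$ be its image in $PGL(U_i)$. If $H\neq H_0$, then $F_1\cong F_2$.

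- If neither $F_i$ is polyhedral, then $H$ has an abelian subgroup of index $\le 8$.
- If exactly one is polyhedral, then $H=H_0$ and $\delta(H)\le 4\cdot60$.
- If both are polyhedral, then $\delta(H)\le|\overline H|\le 7200$, where $\overline H$ is $H$ modulo scalars.

It remains to treat the last case when $\mathfrak m^2/\mathfrak m^3=S^2U_1^*\otimes S^2U_2^*$ is reducible. Let $N_1\le F_1$ be the kernel of $\overline H_0\to F_2$, and define $N_2\le F_2$ in the same way.

A polyhedral group acts irreducibly on $S^2U_i^*$. If $N_1$ were polyhedral, every $H_0$-submodule would have the form $S^2U_1^*\otimes W$ with $W$ stable under $F_2$. The module would then be irreducible. The same applies to $N_2$. Hence each $N_i$ is trivial or $V_4$.

If $N_1=1$, then $|\overline H_0|\le 60$. If $N_1=V_4$, then $F_2/N_2\cong F_1/N_1$ is solvable, so $|F_2|\le24$ and $|\overline H_0|\le 96$. Therefore $\delta(H)\le|\overline H|\le192$. ∎

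**Key Proposition 2.3.** *Suppose that $X\subset\mathbf P^r$ is non-degenerate and is an intersection of quadrics, with $5\le r\le 12$. Suppose that $H$ acts by projective transformations and that $P$ is Gorenstein. Then $\delta(H)\le240$.*

*Proof.* By (2.2) we may assume that $P$ is a node, and we must find a non-zero proper submodule of $\mathfrak m^2/\mathfrak m^3$.

Let $\mathbf T\cong\mathbf P^4$ be the embedded tangent space at $P$. The linear forms vanishing on $\mathbf T$ form a space of dimension $r-4\le 8$. Their restrictions to $X$ lie in $\mathfrak m^2$, and they span an $H$-stable subspace $W$ of $\mathfrak m^2/\mathfrak m^3$. This subspace is proper.

Suppose that $W=0$. Take affine coordinates centred at $P$. A quadric containing $X$ has an equation $\ell+Q=0$, with $\ell$ linear and vanishing on $\mathbf T$, and $Q$ homogeneous of degree 2. In $\mathfrak m^2/\mathfrak m^3=S^2T^*/\langle q\rangle$, the class of $\ell$ equals that of $-Q|_T$. So $Q|_T$ is a multiple of $q$.

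Thus every quadric containing $X$ contains the three-dimensional cone $\{q=0\}\subset\mathbf T$. Then $X$ equals this cone, which contradicts $r\ge5$. ∎

## §3. The proofs of Theorems A, B and C

The three theorems will follow from the next one, which is proved in (3.2)–(3.9).

**Theorem 3.1.** *Let $X$ be a rationally connected threefold and $G\subset\mathrm{Bir}(X)$ a finite group. Then $G$ is small or $(X,G)$ is standard.*

We regularize the action and run the $G$-equivariant minimal model program; see [Pr1]. So we may assume that $X$ is terminal and $G\mathbf Q$-factorial, with a $G$-Mori fibre space structure $X\to Z$. Here $Z$ is a rational surface, or $\mathbf P^1$, or a point. We keep the notation $F$, $B$, $K$ of §1.

**Lemma 3.2.** *(3.1) holds if $\dim Z=2$.*

*Proof.* The generic fibre is a smooth conic. We apply (1.5) to $B$.

Let $F$ be polyhedral. In cases (a) and (c), (1.4)(1) gives $\delta(G)\le 60\cdot1440=86400$. In case (b), either $|G|\le24\cdot7200=172800$, or $F=A_5$. In the latter case $G=A_5\times B$, and the pair is standard by (1.3).

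Let $F$ be non-polyhedral. In cases (a) and (b) we have $j(G)\le 14400$ by (1.4)(2). In case (c), (1.4)(3) gives an abelian subgroup of index $\le 72\cdot6=432$. So $\delta(G)\le186624$. ∎

**Lemma 3.3.** *(3.1) holds if $Z=\mathbf P^1$.*

*Proof.* The geometric generic fibre $S=X_{\overline K}$ is a smooth del Pezzo surface. The field $\overline K$ is abstractly isomorphic to $\mathbf C$, so (1.5) applies to $F$.

*Case 1: $B$ is polyhedral.* If $F$ is in case (a) or (c), then $F$ has a characteristic abelian subgroup of index $\le1440$. Hence $j(G)\le86400$. If $F$ is in case (b) and $B\ne A_5$, then $|G|\le172800$.

Suppose that $F$ is in case (b) and $B=A_5$. Then $S\cong\mathbf P^1\times\mathbf P^1$, since no other del Pezzo surface admits a faithful action of $A_5^2$. Let $D$ be the centralizer in $G$ of $A_5^2\le F$. It is normal in $G$ and meets $F$ trivially.

The quotient $G/(A_5^2\cdot D)$ embeds in the 2-group $\mathrm{Out}(A_5^2)$. So $D$ is not solvable, and it maps isomorphically onto $B$. Thus $G=F\times D$, and the pair is standard by (1.3).

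*Case 2: $B$ is not polyhedral.* Let $G'=\langle F,g\rangle$ be the inverse image of a cyclic subgroup of index $\le2$ in $B$. Extend $g$ to a semilinear automorphism of $S$.

Suppose that $K_S^2\le5$. Then $|F|\le648$, and $F$ acts faithfully on $\mathrm{Pic}(S)$. The element $g$ acts on $\mathrm{Pic}(S)$ through the Weyl group, whose elements have order $\le30$. So the centralizer of $F$ in $G'$ has index $\le 648\cdot30$. It is abelian by (1.1)(5) and normal in $G$. Hence $j(G)\le38880$.

Suppose that $K_S^2\ge6$. Then $S=(S_0)_{\overline K}$ for a complex del Pezzo surface $S_0$. Put $\Gamma=\mathrm{Aut}(S_0)$, a linear algebraic group. Homomorphisms from a finite group to $\Gamma$ are rigid up to conjugacy, so we may assume that $F\subset\Gamma(\mathbf C)$.

Now $g$ is the product of an element of $\Gamma(\overline K)$ and a $\mathbf C$-automorphism of $\overline K$, and the latter commutes with $F$. Hence the elements of $\Gamma$ which induce the same automorphism of $F$ as $g$ form a non-empty union of components of the normalizer of $F$. Every component contains a complex point of finite order. Choose such a point $h$, and put $F'=\langle F,h\rangle\subset\mathrm{Aut}(S_0)$.

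Let $N$ be a common multiple of the orders of $g$ and $h$. The group $F:C_N$, formed with this automorphism, maps onto $G'$ and embeds in $F'\times C_N$. By (1.1) and (1.5),
$$\delta(G)\le4\,\delta(F')\le28800.\qquad∎$$

From now on $Z$ is a point. Thus $X$ is a terminal Fano threefold with $\mathrm{rank}\,\mathrm{Cl}(X)^G=1$. If a point $P$ has an orbit of length $N$ and stabilizer $H$, then (1.1) gives
$$j(G)\le N^2\,\delta(H). \tag{$*$}$$

**Lemma 3.4.** *If $X$ is not Gorenstein, then $G$ is small.*

*Proof.* The orbifold Riemann–Roch formula [Re] gives $-K_X\cdot c_2+\sum(r_i-1/r_i)=24$, where the sum runs over the basket of $X$. We have $-K_X\cdot c_2\ge0$ by [KMMT]. So there are at most 16 non-Gorenstein points. By (2.1) and $(*)$, $j(G)\le16^2\cdot360=92160$. ∎

**Fact 3.5.** *Suppose that $X$ is Gorenstein and $\mathrm{Pic}(X)=\mathbf ZL$ with $L$ ample. Write $-K_X=\iota L$. Put $d=L^3$ if $\iota=2$, and $2g-2=L^3$ if $\iota=1$. Then one of the following holds.*

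1. *$\iota\ge3$, or $d\le3$, or $g\le3$. The section ring of $L$ has at most five generators of degree 1, at most one of each of the degrees 2 and 3, and no others.*
2. *$g=4$ and $X\subset\mathbf P^5$ is a complete intersection of type $(2,3)$, or $g=5$ and $X\subset\mathbf P^6$ is one of type $(2,2,2)$.*
3. *$d\in\{4,5\}$ or $g\in\{6,7,8,9,10,12\}$. The system $|L|$ embeds $X$ in $\mathbf P^{d+1}$ or $\mathbf P^{g+1}$ as an intersection of quadrics. There are at most 29 singular points, and there are none if $g=12$.*

Indeed, $X$ deforms to a smooth Fano threefold $X_t$ with the same Picard number, index and degree [Na], [JR]. So these invariants are in Iskovskikh's list [IP]. For the projective models, which use $\mathrm{rank}\,\mathrm{Cl}(X)^G=1$, see [Pr2, I], [Pr3] and [PS2]. By [Na], the number of singular points is at most $19+h^{1,2}(X_t)$, and $h^{1,2}(X_t)\le10$ in (3). The smoothness for $g=12$ is proved in [Pr3].

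**Lemma 3.6.** *In cases (1) and (2) of (3.5), $G$ is small.*

*Proof.* In case (1), a finite central extension of $G$ acts on the section ring. So $G$ is a quotient of a finite subgroup of $GL_5\times GL_1\times GL_1$, and $\delta(G)\le25920$.

Let $g=4$, and let $Q$ be the unique quadric containing $X$. Then $X$ is singular along $X\cap\mathrm{Sing}\,Q$. Since the singularities of $X$ are isolated, $\dim\mathrm{Sing}\,Q\le1$.

- If $Q$ is smooth, then $G\subset PGL_4:C_2$, so $\delta(G)\le4\cdot25920$.
- If $\mathrm{Sing}\,Q$ is a point, then $G$ is a quotient of a finite subgroup of $GL_5\times GL_1$.
- If $\mathrm{Sing}\,Q$ is a line, it meets $X$ in one, two or three points. By (2.2) and $(*)$, $j(G)\le 9\cdot7200$.

Let $g=5$. Let $G_0$ be the kernel of the action of $G$ on the net of quadrics through $X$, so that $G/G_0\subset PGL_3$. Since $X$ has isolated hypersurface singularities, only finitely many members of the net are singular at a point of $X$. By Bertini's theorem, a general pencil in the net therefore has a smooth base locus.

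Such a pencil is diagonal, with seven distinct singular members. The group $G_0$ fixes their vertices, so it consists of sign changes of the coordinates. In particular $G_0$ is abelian of exponent $\le2$. If $G/G_0$ is primitive, then $j(G)\le360$.

Otherwise $G/G_0$ has a diagonalizable subgroup $A$ of index $\le12$. The group $A$ permutes the common eigenspaces of $G_0$, of which there are at most seven. An abelian subgroup of $S_7$ has order $\le12$. So a subgroup of index $\le 12$ in $A$ preserves every eigenspace, and its inverse image centralizes $G_0$.

By (1.1)(5), $G$ has an abelian subgroup of index $\le12\cdot12\cdot2=288$. Hence $\delta(G)\le82944$. ∎

**Lemma 3.7.** *In case (3) of (3.5), $G$ is small.*

*Proof.* If $X$ is singular, then $g\neq12$ and (2.3) applies. By $(*)$,
$$j(G)\le29^2\cdot240=201840.$$

Now let $X$ be smooth. If $d=4$, then $G$ permutes the six singular quadrics through $X$, and the kernel consists of sign changes. So $j(G)\le720$. If $d=5$, then $\mathrm{Aut}(X)=PGL_2$ [KPS].

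If $g=6$, then $X$ carries the Gushel bundle $\mathcal E$ [DK]. It is simple of rank 2, invariant under $\mathrm{Aut}(X)$, and has $\det\mathcal E=L$ and $h^0(\mathcal E)=5$. The image of $\Lambda^2H^0(\mathcal E)$ in $H^0(L)$ has codimension $\le1$. A finite central extension of $G$ acts on $\mathcal E$. So $G$ is a quotient of a finite subgroup of $GL_5\times GL_1$.

If $g\ge7$, then $G$ acts faithfully on the Hilbert scheme $S$ of conics on $X$, which is one of the following surfaces [KPS].

- For $g=7$, $S$ is the symmetric square of a curve of genus 7. For $g=8$, it is the Fano surface of a smooth cubic threefold. These are minimal of general type, with $K_S^2=114$ and $45$. Xiao's bound [Xi] gives $|G|\le42^2K_S^2\le201096$.
- For $g=9$, $S$ is ruled over a curve of genus 3. The action on the curve has order $\le168$, and its kernel has a characteristic abelian subgroup of index $\le 60$. So $j(G)\le 10080$.
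- For $g=10$, $S$ is an abelian surface. The quotient of $G$ by its translations embeds in $GL_4(\mathbf Z)$, so it has order $\le1152$.
- For $g=12$, $S=\mathbf P^2$, and $\delta(G)\le360$. ∎

**Fact 3.8** ([Pr2, II]). *If $X$ is Gorenstein and has Picard number $\ge2$, then it is one of the following.*

1. *A divisor of bidegree $(2,2)$ or $(1,1)$ in $\mathbf P^2\times\mathbf P^2$, or a double cover of the latter branched along a divisor of bidegree $(2,2)$.*
2. *A threefold of Picard number 2 whose two extremal contractions are birational morphisms onto $\mathbf P^3$, or onto quadrics in $\mathbf P^4$.*
3. *An intersection of divisors of tridegrees $(1,1,0)$, $(1,0,1)$, $(0,1,1)$ in $(\mathbf P^2)^3$.*
4. *A divisor of multidegree $(1,1,1,1)$ in $(\mathbf P^1)^4$.*
5. *$(\mathbf P^1)^3$, or its double cover branched along a divisor of tridegree $(2,2,2)$.*

The morphisms to the factors, and the two contractions in (2), correspond to the extremal rays of the nef cone. Since $\mathrm{rank}\,\mathrm{Pic}(X)^G=1$, the group $G$ permutes them transitively.

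**Lemma 3.9.** *(3.1) holds in the situation of (3.8).*

*Proof.* Let $G_0\le G$ be the subgroup preserving each of these morphisms, and let $F_i$ be its image on the $i$-th target. By transitivity the groups $F_i$ are projectively equivalent. In the double cover cases, $G_0$ is a quotient of a finite subgroup of the product of the corresponding general linear groups with one more factor $GL_1$.

(1) If $F_i\ne A_6$, then $\delta(G)\le 4\cdot216^2=186624$. If $F_i=A_6$, the image of $G_0$ in $PGL_3^2$ is $A_6$ or $A_6^2$. The group $A_6^2$ preserves no divisor of bidegree $(1,1)$ or $(2,2)$. So $|G|\le1440$.

(2) Here $G_0$ embeds in $PGL_4$ or $PGL_5$. So $\delta(G)\le4\cdot25920$.

(3) The projection to any two factors maps $X$ birationally onto a divisor of bidegree $(1,1)$. If $F_1$ is irreducible, the two bilinear forms involving the first factor are non-degenerate. Then $G_0\cong F_1$, and $\delta(G)\le6^2\cdot360$. Otherwise all the $F_i$ are reducible and $G_0\subset F_1\times F_2$. Then $\delta(G)\le6^2\cdot60^2=129600$.

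(4) The projection to any three factors is birational. So $G_0$ embeds in the product of any three of the $F_i$. If these are not polyhedral, then $G$ has an abelian subgroup of index $\le24\cdot8$, and $\delta(G)\le36864$.

Let them be polyhedral. If $G_0=F_1\times F_2\times F_3$, then each of these factors maps injectively, hence isomorphically, to $F_4$. Their images commute, which is absurd. So $G_0$ is a proper subdirect product. Therefore $|G_0|\le 24^3/2$ or $|G_0|\le 60^2$, and $|G|\le24\cdot6912=165888$.

(5) If the $F_i$ are not polyhedral, then $G$ has an abelian subgroup of index $\le48$. Otherwise let $\overline G$ be the image of $G$ in $PGL_2^3:S_3$. The kernel has order $\le2$, so $j(G)\le|\overline G|$.

We have $|\overline G|\le6\cdot24^3=82944$, unless the image of $G_0$ is $A_5^3$. That group preserves no divisor of tridegree $(2,2,2)$. So in this last case $X=(\mathbf P^1)^3$, and the pair is standard by (1.6). ∎

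This finishes the proof of (3.1).

**Proofs of Theorems A, B and C.** If $j(G)\ge216000$, then $(X,G)$ is standard by (3.1). Conversely, suppose that $G$ contains $A_5^3$. Every normal abelian subgroup of $G$ meets $A_5^3$ trivially, so $j(G)\ge216000$. Together with (1.6), this proves Theorems B and C.

It follows that $j(G)\le1296000$ in all cases. Equality holds for $A_5^3:S_3$ acting on the rational threefold $(\mathbf P^1)^3$. This proves Theorem A. ∎
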